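# Estimation of the Support of Generalized Wendland and Spherical Covariance Functions under Fixed Domain Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when the range of a compactly supported covariance function can be learned from one realization of a Gaussian field on a bounded domain of $\mathbb R^d$, $d\le3$. Our class contains the generalized Wendland (GW), spherical, circular and cubic models. The range of a GW model is known not to be consistently estimable when the covariance is smooth enough at the edge of its support. We treat the two remaining regimes.

Below a critical edge smoothness, the maximum likelihood estimator of the range is consistent, asymptotically normal and efficient at quasi-uniform sites, with or without a nugget. For the spherical model and the original Wendland functions without nugget, its rate is $n^{3/4}$ in the plane and $n^{5/6}$ in space.

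At the critical smoothness, distinct ranges give orthogonal Gaussian measures, but estimability depends on an explicit functional $\Lambda$ of the domain. Maximum likelihood is consistent when $\Lambda>1$, and no estimator is when $\Lambda<1$. For the circular model on an interval, the transition occurs at a length of exactly 17 times the range.

## 1. Introduction

Many covariance models of geostatistics vanish beyond a finite distance $\beta$, called the range or compact support. This parameter gives the distance at which observations become independent, and it controls the sparsity of the covariance matrix. It is commonly fitted by maximum likelihood (ML).

For the best known of these models, the practice has little theoretical support. The increasing domain theory of Mardia and Marshall (1984) needs two continuous derivatives in the parameters, which the spherical model lacks. Mardia and Watkins (1989) found that its likelihood can have many local maxima.

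Under fixed domain asymptotics, a parameter can be estimated consistently only if it is microergodic, that is, only if distinct values give orthogonal Gaussian measures (Stein, 1999). For the Matérn model with $d\le3$, the range is not microergodic, while a combination of range and variance is (Zhang, 2004). The ML estimator of this combination is asymptotically normal (Wang and Loh, 2011; Kaufman and Shaby, 2013). The Matérn range becomes microergodic for $d\ge4$ (Anderes, 2010; Pillai, 2026), and Simas and Wallin (2026) study local asymptotic normality for parameters of the spectral tail. In these results the information comes from the behavior of the covariance at the origin.

The closest work to ours is Bevilacqua, Faouzi, Furrer and Porcu (2019). The GW model has a shape parameter $\mu$ and is valid for $\mu\ge\lambda$, with $\lambda$ defined below. They show that $\beta$ is not microergodic when $\mu>\lambda+d/2$, and they study joint ML estimation when $\mu\ge\lambda+3$. These conditions exclude all of Wendland's original functions of minimal degree. Stein and Handcock (1989) had observed that the edge of the spherical model can affect kriging. To our knowledge, no fixed domain rate or limit law has been available for an estimator of the support.

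We obtain the following results, stated here for the GW model on a domain that contains two points at distance $\beta$.

First, for $\mu<\lambda+d/2$, the range and the variance are separately estimable. The ML estimator of $\beta$ is asymptotically normal and efficient, with rate $n^{1/2+(1+\lambda-\mu)/d}$ for exact data. We also find the optimal rate with an unknown nugget. Only the triangular function on the line is left out.

Second, for $\mu=\lambda+d/2$, the range is microergodic, but it is estimable only when the domain is large enough. We find the threshold exactly and show that ML attains it. Thus microergodicity does not imply estimability, even within the GW class. The reason is that the log-likelihood behaves as a logarithmically correlated process in $\beta$, and the threshold is that of Gaussian multiplicative chaos (Kahane, 1985).

Section 2 introduces the models. Section 3 bounds the distances between their Gaussian measures. Sections 4 and 5 contain the two main theorems. Section 6 applies them to classical models, and Section 7 discusses what remains open.

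## 2. Compactly supported covariance models

Throughout, $d\in\{1,2,3\}$, and $D\subset\mathbb R^d$ is a bounded open set whose boundary has Lebesgue measure zero. We write $k(s)=\int e^{i\omega\cdot s}\hat k(\omega)\,d\omega$, $z=\|\omega\|$ and $\langle z\rangle=(1+z^2)^{1/2}$. Constants hidden in $\lesssim$ and $\asymp$ are uniform in $n$ and in the parameters. For symmetric operators these symbols compare quadratic forms. The letter $c$ denotes a positive constant that may change.

**Condition A.** The function $\varphi(\|\cdot\|)$ is a correlation function on $\mathbb R^d$. Moreover, $\varphi$ vanishes on $[1,\infty)$, is $C^\infty$ on $(0,1)$, and satisfies
$$\varphi(r)=a_0(r^2)+a_1(r^2)G_\nu(r)\ \text{ near }0,\qquad \varphi(r)=(1-r)_+^\alpha\, b(r)\ \text{ near }1 .$$
Here $\nu>0$, $\alpha>1$, and $a_0,a_1,b$ are $C^\infty$ with $a_1(0)b(1)\ne0$. We set $G_\nu(r)=r^{2\nu}\log r$ for integer $\nu$, and $G_\nu(r)=r^{2\nu}$ otherwise.

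We assume Condition A from now on, with $\varphi$ known, and put
$$\lambda=\nu+d/2,\qquad \delta=\alpha-2\nu-(d-1)/2 .$$
The index $\delta$ compares the smoothness at the edge with the smoothness at the origin.

On $[0,1]$, the GW function $\varphi_{\mu,\kappa}$ is proportional to
$$(1-r^2)^{\mu+\kappa}\,{}_2F_1\big(\tfrac\mu2,\tfrac{\mu+1}2;\mu+\kappa+1;1-r^2\big)$$
(Chernih and Hubbert, 2014). By the connection formulas for ${}_2F_1$, it satisfies Condition A for $\kappa\ge0$, $\mu\ge\lambda$ and $\mu+\kappa>1$, with
$$\nu=\kappa+1/2,\qquad\alpha=\mu+\kappa,\qquad\delta=\mu-\lambda .$$
Other examples appear in Section 6.

Let $Z$ be a zero mean Gaussian field with covariance
$$\sigma^2\varphi(\|s\|/\beta)=mK_\beta(s),\qquad m=\sigma^2\beta^{-2\nu},\qquad K_\beta(s)=\beta^{2\nu}\varphi(\|s\|/\beta).$$
The support $\beta$ lies in a compact interval $I\subset(0,\infty)$. A dot denotes $\partial_\beta$.

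**Lemma 1.** *We have $\delta\ge0$ and $K_\beta=S_\beta+E_\beta$, where $E_\beta(s)=(\beta-\|s\|)_+^\alpha b_1(s,\beta)$ and $b_1$ is smooth and vanishes for $\|s\|\le\beta/2$. There are constants $c_0>0$, $a\neq0$ and $\vartheta$ such that, as $z\to\infty$,*
$$\hat S_\beta=c_0z^{-2\lambda}\{1+O(z^{-2})\},\qquad \hat E_\beta=c_0z^{-2\lambda}\,a(\beta z)^{-\delta}\{\cos(\beta z-\vartheta)+O(z^{-1})\}.$$
*For $j=1,2$, we have $|\partial_\beta^j\hat S_\beta|\lesssim\langle z\rangle^{-2\lambda-2}$ and $|\partial_\beta^j\hat E_\beta|\lesssim\langle z\rangle^{-2\lambda-\delta+j}$.*

*Proof.* Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_1$ is $\varphi$ times a smooth cutoff that equals one near $r=1$ and is supported close to it.

The function $\varphi_0(\|\cdot\|)$ is compactly supported and smooth off the origin. Away from $\omega=0$, the Fourier transform of $G_{\nu+j}(\|\cdot\|)$ is a nonzero multiple of $z^{-2\lambda-2j}$. Taylor expansion of $a_1$ therefore gives a termwise differentiable expansion $\hat\varphi_0\sim c_0z^{-2\lambda}+c_0'z^{-2\lambda-2}+\cdots$ with $c_0\ne0$.

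Next, $\hat\varphi_1(z)=(2\pi)^{-d/2}z^{1-d/2}\int r^{d/2}J_{d/2-1}(rz)\varphi_1(r)\,dr$. The large argument expansion of the Bessel function and the endpoint expansion of Fourier integrals give
$$\hat\varphi_1(z)=2(2\pi)^{-(d+1)/2}\,\Gamma(\alpha+1)b(1)\,z^{-2\lambda-\delta}\{\cos(z-\vartheta)+O(z^{-1})\}.$$
They also show that the derivatives of $\hat\varphi_1$ are $O(z^{-2\lambda-\delta})$. Since $\hat\varphi\ge0$, we must have $\delta\ge0$ and $c_0>0$. The claims now follow from $\hat K_\beta(\omega)=\beta^{2\lambda}\hat\varphi(\beta z)$. ∎

For the GW model, Theorems 1 and 2 of Bevilacqua et al. (2019) give $|a|=2^{1-\lambda}\Gamma(\mu)/\Gamma(\lambda)$.

The data $Y$ are collected at distinct sites $s_1,\dots,s_n\in D$, which may depend on $n$. Write $[k]$ for the matrix with entries $k(s_i-s_j)$. We consider two cases:

- *exact data:* $\theta=(m,\beta)$, and $Y$ has covariance $\Sigma_\theta=m[K_\beta]$;
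- *noisy data:* $\theta=(m,\beta,\tau)$, and independent Gaussian errors give $\Sigma_\theta=m[K_\beta]+\tau\,\mathrm{Id}$.

The parameter ranges over a compact rectangle $\Theta$ with positive coordinates. The true value $\theta_0$ is interior, and $\Sigma_0=\Sigma_{\theta_0}$.

Let $h=\sup_{s\in D}\min_i\|s-s_i\|$ and $\underline h=\min_{i\ne j}\|s_i-s_j\|$. A sequence of designs with $h\to0$ is *admissible* if $\underline h\ge h^C$ for some $C$ and all large $n$. It is *quasi-uniform* if $\underline h\gtrsim h$, in which case $h\asymp n^{-1/d}$. Mildly perturbed grids are quasi-uniform. Independent uniform sites in a Lipschitz domain are almost surely admissible.

Finally, define the resolution $\ell$ and the rate $r_n$ by
$$\ell=\begin{cases}h&\text{for exact data},\\ h^{d/(2\lambda)}&\text{for noisy data},\end{cases}\qquad r_n=\ell^{\,\delta-1-d/2}=\ell^{\,\alpha-2\lambda-1/2},$$
and put $t=\log(1/\ell)$.

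## 3. Equivalence and separation of Gaussian measures

Let $P(m,\beta)$ denote the law of $\{Z(s),s\in D\}$. We first recall the known regime.

**Theorem 1** (Bevilacqua et al., 2019). *For the GW model with $\delta>d/2$, the measures $P(m,\beta)$ and $P(m_0,\beta_0)$ are equivalent if and only if $m=m_0$.*

For $\delta\le d/2$ we need to know how fast the measures separate. Let $\|\cdot\|_p$ be the Schatten norm and $\langle A,B\rangle=\operatorname{tr}(AB)$. Put
$$\|A\|_{n,p}=\|\Sigma_0^{-1/2}A\Sigma_0^{-1/2}\|_p,\qquad \|A\|_n=\|A\|_{n,2}.$$
For a function $k$, these norms refer to $[k]$.

We use a compactly supported moving average representation, a device found in Ibragimov and Rozanov (1978) and Wang and Loh (2011). Fix $\varepsilon>0$ and let $\Omega$ be the open $\varepsilon$-neighborhood of $D$. Let $F$ be the convolution of $\langle z\rangle^{-\lambda}$ with the spectral density of a smooth radial correlation function supported in the ball of radius $\varepsilon/2$. Then $F>0$ and $F=\langle z\rangle^{-\lambda}\{1+O(\langle z\rangle^{-2})\}$. Its derivatives of order $j$ are $O(\langle z\rangle^{-\lambda-j})$.

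For $s\in D$, the function $T_s$ with unitary Fourier transform $F(\omega)e^{-i\omega\cdot s}$ belongs to $L^2(\Omega)$. For bounded, real, even $q$, let $\mathcal A(q)$ be the Fourier multiplier $q$ compressed to $L^2(\Omega)$. Then
$$k(s-s')=\big(\mathcal A(\hat k/F^2)T_s,T_{s'}\big)_{L^2},\qquad \|\mathcal A(q)\|_p\lesssim\|q\|_{L^p}\quad(1\le p\le\infty). \tag{1}$$
The inequality is clear for $p=\infty$. For $p=1$ it follows from $\operatorname{tr}\mathcal A(|q|)=(2\pi)^{-d}|\Omega|\int|q|$, and interpolation gives the rest. Let $\Pi$ be the projection onto the span of the $T_{s_i}$, and let $\mathcal A_n(q)=\Pi\mathcal A(q)\Pi$.

**Lemma 2.** *Uniformly over designs and over $\Theta$:*

1. *$\mathcal A(\hat K_\beta/F^2)\asymp\mathrm{Id}$ and $\Sigma_\theta\asymp\Sigma_0$;*
2. *$\|k\|_{n,p}\lesssim\|\langle z\rangle^{2\lambda}\hat k\|_{L^p}$;*
3. *$\Sigma_0\gtrsim\underline h^{2\nu}\mathrm{Id}$, and $\Sigma_0\gtrsim n\ell^{2\lambda}\mathrm{Id}$ for quasi-uniform designs.*

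*Proof.* The function $\hat K_\beta/F^2$ is bounded and nonnegative, but it may have zeros. We use the Logvinenko–Sereda theorem (see Kovrijkine, 2001): if a set $U$ meets every cube of side $R$ in measure at least $\gamma>0$, then $\int_U|\hat g|^2\ge c(R,\gamma,\Omega)\int|\hat g|^2$ for all $g\in L^2(\Omega)$. By Lemma 1, $\hat K_\beta/F^2\ge c$ wherever $z$ is large and $a\cos(\beta z-\vartheta)\ge0$, and this is such a set. Point 1 follows by (1).

In particular, $\Sigma_0\gtrsim W$, where $W$ is the Gram matrix of the $T_{s_i}$. The matrix $W^{-1/2}[k]W^{-1/2}$ represents $\mathcal A_n(\hat k/F^2)$ in an orthonormal basis. This proves Point 2.

For Point 3, regard $v\in\mathbb R^n$ as a measure on the sites, so that $v'Wv\asymp\|v\|_{H^{-\lambda}}^2$. A sum $g$ of disjoint smooth bumps of width $\underline h$ with $g(s_i)=v_i$ has $\|g\|_{H^\lambda}\lesssim\underline h^{-\nu}\|v\|$, by interpolation between integer orders. Since $\int g\,dv=\|v\|^2$, we get $W\gtrsim\underline h^{2\nu}\mathrm{Id}$. For quasi-uniform designs, $n\ell^{2\lambda}$ is of order $h^{2\nu}$ for exact data and of order one for noisy data. ∎

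By Lemmas 1 and 2 and the Feldman–Hájek theorem, $P(m,\beta)$ and $P(m,\beta_0)$ are equivalent for every model with $\delta>d/2$. They are also equivalent, for any $\delta$, when $\operatorname{diam}D<\min(\beta,\beta_0)$, because $E_\beta-E_{\beta_0}$ then agrees on $D-D$ with a smooth compactly supported function. Some geometric condition is therefore needed below.

**Lemma 3.** *Let $\delta\le d/2$ and let the designs be quasi-uniform. Then*
$$\|K_\beta\|_{n,1}\lesssim\ell^{-d},\qquad\|\dot K_\beta\|_n\lesssim r_n,\qquad\|\dot K_\beta\|_{n,\infty}\lesssim r_n\ell^{1/2}.$$
*For $|\beta-\beta'|\le\ell$, we also have $\|\dot K_\beta-\dot K_{\beta'}\|_n\lesssim r_n(|\beta-\beta'|/\ell)^c$.*

*Proof.* Split $\hat K_\beta$ at $z=1/\ell$ into two nonnegative parts. By Lemma 2, the first contributes $O(\ell^{-d})$ to the trace norm. The second contributes $O(n\ell^{2\nu}/(n\ell^{2\lambda}))=O(\ell^{-d})$.

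Fix a smooth $\chi$ with values in $[0,1]$, equal to one on $[0,1/2]$ and to zero on $[1,\infty)$. Let $\rho_\ell$ be the convolution kernel with multiplier $\chi(\ell z)$. It reproduces polynomials. Write
$$\dot K_\beta=(\dot S_\beta+\dot E_\beta*\rho_\ell)+R_\beta .$$
By Lemmas 1 and 2 and $d\le3$, the term in parentheses has $\|\cdot\|_n\lesssim r_n$ and $\|\cdot\|_{n,\infty}\lesssim1+\ell^{\delta-1}\lesssim r_n\ell^{1/2}$. Its $\beta$-derivative has $\|\cdot\|_n\lesssim r_n/\ell$. It remains to treat $R_\beta$.

Fix $s\in D-D$ and an integer $M\ge\alpha+1$, and put $x=|\|s\|-\beta|$. The value $\dot E_\beta(s+w)$ differs from the Taylor polynomial at $s$ of degree $\lceil\alpha\rceil-2$ by $O(\|w\|^{\alpha-1})$. Within distance $x/2$ of $s$, the derivatives of order $j\ge\alpha-1$ are $O(x^{\alpha-1-j})$. Treating $\|w\|\le x/2$ and $\|w\|>x/2$ separately, we see that the Taylor remainder after degree $M-1$ is $O(x^{\alpha-1-M}\|w\|^M)$. Integrating both remainder bounds against $\rho_\ell$ gives
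$$|R_\beta(s)|\lesssim\ell^{\alpha-1}(1+x/\ell)^{-2}. \tag{2}$$

A spherical shell of width $\ell$ around a site contains $O(n\ell)$ sites. Hence $[R_\beta]$ has Frobenius norm $O(n\ell^{\alpha-1/2})$ and absolute row sums $O(n\ell^\alpha)$. Dividing by $n\ell^{2\lambda}$ gives $\|R_\beta\|_n\lesssim r_n$ and $\|R_\beta\|_{n,\infty}\lesssim r_n\ell^{1/2}$.

Let $\Delta=|\beta-\beta'|\le\ell$. If $\alpha\le2$, then $|R_\beta-R_{\beta'}|\lesssim\Delta^{\alpha-1}$. If $\alpha>2$, the first Taylor argument applied to $\partial_\beta^2E_\beta$ gives $|R_\beta-R_{\beta'}|\lesssim\Delta\ell^{\alpha-2}$. Taking the geometric mean with (2),
$$|R_\beta(s)-R_{\beta'}(s)|\lesssim(\Delta/\ell)^c\,\ell^{\alpha-1}(1+x/\ell)^{-1}.$$
This is still square summable over the shells, which proves the last claim. ∎

The matching lower bound uses local contrasts that annihilate polynomials, in the spirit of Loh (2015). Fix an integer $M>\alpha+2\lambda$ and a compact set $D'\subset D$. Suppose that the signed measures $v_x$, $x\in D'$, have bounded total variation, are supported in the balls $B(x,2H)$, and annihilate polynomials of degree at most $M$. Sobolev embedding and the Bramble–Hilbert lemma (Dupont and Scott, 1980) give $|\int g\,dv_x|\lesssim H^{\lambda-d/2}|g|_{H^\lambda(B(x,2H))}$, where $|\cdot|_{H^\lambda}$ is the top order seminorm. Integrating over $x$,
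$$\int_{D'}\Big|\int g\,dv_x\Big|^2dx\lesssim H^{2\lambda}\|g\|_{H^\lambda}^2. \tag{3}$$

To construct such measures, let $H$ and $h/H$ be small. For a bounded function $\psi$ on the unit ball, let $v_x[\psi]$ be obtained by moving the mass $\psi(w)\,dw$ to a site nearest to $x+Hw$. In the coordinates $(s-x)/H$, this moves mass by at most $h/H$. So the map from polynomials $\psi$ of degree at most $M$ to the moments of $v_x[\psi]$ up to order $M$ is an $O(h/H)$ perturbation of an invertible Gram matrix. This has two consequences.

First, some bounded polynomial $\psi$ makes $v_x[\psi]$ agree with evaluation at $x$ on polynomials of degree at most $M$. Apply (3) to the difference, with $H$ a large multiple of $h$. This recovers a known sampling inequality (see Narcowich, Ward and Wendland, 2005):
$$\|g\|_{L^2(D')}\lesssim h^\lambda\|g\|_{H^\lambda}\quad\text{if $g$ vanishes at all sites.} \tag{4}$$

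Second, fix a nonzero smooth radial $\psi$, supported in the unit ball, whose moments up to order $M$ vanish. There are polynomials $p_x=O(h/H)$ such that $v_x:=v_x[\psi+p_x]$ annihilates polynomials of degree at most $M$. As $h/H\to0$, the rescaled $v_x$ converge weakly to $\psi(w)\,dw$, uniformly in $x$.

Regard $v_x$ as a vector in $\mathbb R^n$ and put $Vf=\int_{D'}f(x)v_x\,dx$. By duality, (3) gives $\|Vf\|_{H^{-\lambda}}\lesssim H^\lambda\|f\|_{L^2}$. The entries of $v_x$ are $O((h/H)^d)$, so Schur's test gives $\|Vf\|^2\lesssim h^d\|f\|_{L^2}^2$. For $H\ge\ell$ we conclude that $\|\Sigma_0^{1/2}V\|_\infty\lesssim H^\lambda$, for both exact and noisy data. Therefore, for every symmetric matrix $A$,
$$\iint_{D'\times D'}(v_x'Av_y)^2\,dx\,dy\lesssim H^{4\lambda}\|A\|_n^2. \tag{5}$$

**Lemma 4.** *Let $\delta\le d/2$ and $h\to0$, and let $D$ contain two points at distance $\beta_0$. For large $n$:*

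1. *$\|\Sigma_\theta-\Sigma_0\|_n\gtrsim r_n\min(|\beta-\beta_0|,\ell)$ for all $\theta\in\Theta$;*
2. *for quasi-uniform designs, $\|x_1[K_{\beta_0}]+x_3\mathrm{Id}\|_n\gtrsim\ell^{-d/2}|x_1|+\sqrt n\,|x_3|$, where $x_3=0$ for exact data.*

*Proof.* Let $D'$ consist of two small closed balls whose centers are at distance $\beta_0$. Suppose that Point 1 fails. Then the ratio of its two sides tends to zero along a sequence of sample sizes and of parameters $\theta$ with $\beta\ne\beta_0$.

Put $H=L\ell$ and $u=(\beta-\beta_0)/H$. If $L\to\infty$ slowly enough, then $H\to0$ and $\|\Sigma_\theta-\Sigma_0\|_n=o(H^{\delta-d/2}\min(|u|,1))$. Since $4\lambda+2\delta-d=2\alpha+1$, (5) gives
$$\iint\{v_x'(\Sigma_\theta-\Sigma_0)v_y\}^2\,dx\,dy=o\big(H^{2\alpha+1}\min(u^2,1)\big). \tag{6}$$

Consider pairs with $\|x-y\|=\beta_0+H\varrho$ and $\varrho$ bounded. The supports of $v_x$ and $v_y$ are disjoint, so the nugget does not contribute. Put $b_0=\beta_0^{2\nu-\alpha}b(1)$. After passing to a subsequence, there are two cases.

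*Case $|u|\to\infty$.* By Taylor's theorem, $K_\beta$ contributes $O(H^{M+1}|\beta-\beta_0|^{\alpha-M-1})=o(H^\alpha)$. Also, $-m_0H^{-\alpha}K_{\beta_0}(\beta_0+H\varrho)$ converges locally uniformly to $g(\varrho)=-m_0b_0(-\varrho)_+^\alpha$. Put $N=1$.

*Case $u\to u_*\in\mathbb R$.* Put $N=|m-m_0|+|u|$ and write
$$mK_\beta-m_0K_{\beta_0}=(m-m_0)K_\beta+m_0Hu\int_0^1\dot K_{\beta_0+\xi Hu}\,d\xi .$$
Evaluate at radius $\beta_0+H\varrho$ and divide by $NH^\alpha$. Along a subsequence, the result converges locally uniformly to
$$g(\varrho)=A_1(u_*-\varrho)_+^\alpha+A_2\int_0^1(\xi u_*-\varrho)_+^{\alpha-1}d\xi,\qquad(A_1,A_2)\ne(0,0).$$
The two terms grow at different rates as $\varrho\to-\infty$, so $g\not\equiv0$.

In both cases, let $\mathbf e=(x-y)/\|x-y\|$. For bounded $w$ we have $\|x-y+Hw\|=\beta_0+H(\varrho+\mathbf e\cdot w)+O(H^2)$. Hence, uniformly over the pairs considered,
$$(NH^\alpha)^{-1}v_x'(\Sigma_\theta-\Sigma_0)v_y-(g*\psi_1)(\varrho)\to0,$$
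where $\psi_1\not\equiv0$ is the one-dimensional marginal of $\psi*\psi$.

The function $g$ has polynomial growth and vanishes on a half-line, and $\psi_1$ has compact support. Taking Laplace transforms shows that $g*\psi_1\not\equiv0$. The pairs with offset in $d\varrho$ have measure at least $cH\,d\varrho$. So the left side of (6) is at least $cN^2H^{2\alpha+1}$. This contradicts (6), because $N\ge\min(|u|,1)$.

Point 2 is immediate for exact data. For noisy data take $H=\ell$ and $x-y=Hw$ with $\|w\|\le1$. By Condition A, $H^{-2\nu}v_x'[K_{\beta_0}]v_y$ converges uniformly to $a_1(0)(G_\nu*\psi*\psi)(w)$. At $w=0$ this is a nonzero multiple of $\int\hat\psi^2z^{-2\lambda}d\omega$. Thus (5) gives $\|K_{\beta_0}\|_n^2\gtrsim\ell^{-d}$.

Let $X=\Sigma_0^{-1/2}[K_{\beta_0}]\Sigma_0^{-1/2}$. By Lemma 3, $\operatorname{tr}X\lesssim\ell^{-d}=o(n)$. Hence $\Sigma_0^{-1}=(\mathrm{Id}-m_0X)/\tau_0$ has Frobenius norm of order $\sqrt n$, and
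$$0\le\langle X,\Sigma_0^{-1}\rangle\lesssim\ell^{-d}=o\big(\|X\|_2\|\Sigma_0^{-1}\|_2\big).$$
The two matrices are asymptotically orthogonal, which proves Point 2. ∎

## 4. Asymptotic properties of the ML estimator of the support

Let $\mathcal L_n(\theta)=-\frac12\{\log\det\Sigma_\theta+Y'\Sigma_\theta^{-1}Y\}$. Let $\hat\theta_n$ be any global maximizer over $\Theta$, and put $\hat\sigma_n^2=\hat m_n\hat\beta_n^{2\nu}$. Let $\mathcal I_n$ be the Fisher information matrix at $\theta_0$. Put $N_n=\operatorname{diag}(\ell^{-d/2},r_n,\sqrt n)$, dropping the last entry for exact data.

**Theorem 2.** *Let $\delta<d/2$, and let $D$ contain two points at distance $\beta_0$. The data may be exact or noisy.*

1. *For admissible designs, $\hat\theta_n$ and $\hat\sigma^2_n$ are consistent, and $\hat\beta_n-\beta_0=O_P(\sqrt t/r_n)$.*
2. *For quasi-uniform designs, $N_n^{-1}\mathcal I_nN_n^{-1}\asymp\mathrm{Id}$ and*
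$$\mathcal I_n^{1/2}(\hat\theta_n-\theta_0)\xrightarrow{\ \mathcal D\ }\mathcal N(0,\mathrm{Id}).$$
*The model is locally asymptotically normal at $\theta_0$, and $\hat\theta_n$ is efficient in the sense of Hájek and Le Cam. In particular, $\hat\beta_n$ has the optimal rate*
$$r_n\asymp n^{1/2+(1-\delta)/d}\ \ \text{(exact data)},\qquad r_n\asymp n^{(1+d/2-\delta)/(2\nu+d)}\ \ \text{(noisy data)}.$$

*Proof.* Put $\xi=\Sigma_0^{-1/2}Y$. For admissible designs, $n$ and $\|\Sigma_\theta^{-1}\|_\infty$ are bounded by powers of $1/\ell$. The entries of $\Sigma_\theta$ and of its first derivatives are uniformly Hölder in $\theta$.

For symmetric $M$ we have $\Pr(|\xi'M\xi-\operatorname{tr}M|>x\|M\|_2)\le2e^{-cx}$. Suppose that $M(\theta)$ is Hölder, with a constant polynomial in $1/\ell$. A union bound over a net of polynomial size then gives, on any subset of $\Theta$,
$$\sup_\theta|\xi'M(\theta)\xi-\operatorname{tr}M(\theta)|=O_P\big(t\sup_\theta\|M(\theta)\|_2+\ell\big). \tag{7}$$

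*Point 1.* As in Ibragimov and Has'minskii (1981), we exclude distant maxima through Hellinger affinities. By Lemma 2, the eigenvalues $x_i$ of $\Sigma_0^{-1}\Sigma_\theta$ lie in a fixed compact subset of $(0,\infty)$. Hence
$$E\,e^{\{\mathcal L_n(\theta)-\mathcal L_n(\theta_0)\}/2}=\prod_i\Big(\frac{2\sqrt{x_i}}{1+x_i}\Big)^{1/2}\le\exp\big(-c\|\Sigma_\theta-\Sigma_0\|_n^2\big).$$

On the event $\|\xi\|^2\le2n$, the function $\mathcal L_n$ has Lipschitz constant at most $\ell^{-C}$ for some $C$. Take an $\ell^{C}$-net of the set $\{\theta:\|\Sigma_\theta-\Sigma_0\|_n^2\ge Qt\}$, with $O(\ell^{-3C})$ points. If $\hat\theta_n$ lies in this set, some net point has $\mathcal L_n(\theta)\ge\mathcal L_n(\theta_0)-1$. By Markov's inequality, this has probability $O(\ell^{cQ-3C})$. For large $Q$ we obtain
$$\|\Sigma_{\hat\theta_n}-\Sigma_0\|_n^2\le Qt\quad\text{with probability tending to one.} \tag{8}$$
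Since $r_n\ell=\ell^{\delta-d/2}\gg\sqrt t$, Lemma 4 gives $|\hat\beta_n-\beta_0|\lesssim\sqrt t/r_n$ on this event.

A maximal $h$-separated subset of the sites is quasi-uniform, with fill distance between $h$ and $2h$. Passing to a subset of the sites does not increase the norm in (8). On this subset, Lemma 3 gives $\|K_{\hat\beta_n}-K_{\beta_0}\|_n\lesssim\sqrt t$. Point 2 of Lemma 4 then gives $|\hat m_n-m_0|\lesssim\sqrt t\,\ell^{d/2}$ and $|\hat\tau_n-\tau_0|\lesssim\sqrt t\,h^{d/2}$.

*Point 2.* Define
$$B_j(\theta)=(N_n)_{jj}^{-1}\,\Sigma_0^{-1/2}(\partial_j\Sigma_\theta)\Sigma_0^{-1/2},\qquad B_j=B_j(\theta_0).$$
The matrix $\bar{\mathcal I}_n=N_n^{-1}\mathcal I_nN_n^{-1}$ has entries $\frac12\langle B_j,B_k\rangle$. Lemmas 2 and 3 give $\|B_j\|_2\lesssim1$ and $\|B_j\|_\infty\lesssim\ell^c$.

Letting $\theta\to\theta_0$ along a line in Point 1 of Lemma 4 gives $\|\sum_jx_jB_j\|_2\gtrsim|x_2|$. Together with Point 2 of that lemma and the triangle inequality, this gives $\|\sum_jx_jB_j\|_2\gtrsim\|x\|$. Hence $\bar{\mathcal I}_n\asymp\mathrm{Id}$.

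Put $u=N_n(\theta-\theta_0)$. By the proof of Point 1, we may restrict attention to $\|u\|\le C\sqrt t$. There $|\beta-\beta_0|/\ell\lesssim\ell^c$, so Lemma 3 gives $\|B_j(\theta)-B_j\|_2\lesssim\ell^c$. Let $\Delta=\Sigma_0^{-1/2}\Sigma_\theta\Sigma_0^{-1/2}-\mathrm{Id}$. Integrating along the segment from $\theta_0$ to $\theta$,
$$\Big\|\Delta-\sum_ju_jB_j\Big\|_2\lesssim\ell^c,\qquad\|\Delta\|_\infty\lesssim\ell^c .$$
Consequently $M_j=(\mathrm{Id}+\Delta)^{-1}B_j(\theta)(\mathrm{Id}+\Delta)^{-1}$ satisfies $\|M_j-B_j\|_2\lesssim\ell^c$.

The normalized score $U(\theta)=N_n^{-1}\nabla\mathcal L_n(\theta)$ has coordinates
$$U_j(\theta)=\tfrac12(\xi'M_j\xi-\operatorname{tr}M_j)-\tfrac12\langle M_j,\Delta\rangle .$$
Applying (7) to $M_j-B_j$ gives, uniformly over $\|u\|\le C\sqrt t$,
$$U(\theta)=U(\theta_0)-\bar{\mathcal I}_nu+O_P(\ell^c). \tag{9}$$

Since $\|B_j\|_\infty\to0$, Lyapunov's theorem applied to linear combinations shows that $\bar{\mathcal I}_n^{-1/2}U(\theta_0)$ is asymptotically standard normal. Integrating (9) gives local asymptotic normality. Finally, $U(\hat\theta_n)=0$ with probability tending to one, so
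$$N_n(\hat\theta_n-\theta_0)=\bar{\mathcal I}_n^{-1}U(\theta_0)+o_P(1).$$
This is the expansion that characterizes efficient estimators. It implies the stated limit, because $\mathcal I_n^{1/2}N_n^{-1}\bar{\mathcal I}_n^{-1/2}$ is an orthogonal matrix. ∎

The proof uses neither a second derivative of the likelihood nor strict positivity of the spectral density. The spherical model in $\mathbb R^3$ has neither property.

## 5. Estimation at the critical smoothness

Now let $\delta=d/2$. For a bounded open set $U$, define
$$\Lambda_U(\beta)=\frac{a^2}{8(2\pi\beta)^d}\int_{S^{d-1}}|U\cap(U+\beta\mathbf e)|\,d\mathbf e,\qquad\Lambda=\Lambda_D .$$
Here $d\mathbf e$ is surface measure, or counting measure on $\{-1,1\}$ when $d=1$. Note that $\Lambda(\beta)>0$ exactly when $D$ contains two points at distance $\beta$.

**Theorem 3.** *Let $\delta=d/2$.*

1. *If $\Lambda(\beta_0)>0$, then $P(m,\beta)\perp P(m_0,\beta_0)$ for all $(m,\beta)\ne(m_0,\beta_0)$.*
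2. *If $\Lambda(\beta_0)>1$, then $\hat\beta_n$ and $\hat\sigma_n^2$ are consistent for exact data at quasi-uniform sites.*
3. *Fix the other parameters, and let $\tilde\beta_n$ be any estimators based on exact or noisy data at any finite subsets of $D$. The set of $\beta$ with $\Lambda(\beta)<1$ at which $\tilde\beta_n$ is consistent has Lebesgue measure zero.*

The exceptional set in Point 3 is unavoidable, since a constant estimator is consistent at one point. The threshold has a simple meaning. Relative to a model with a smoothed edge, the true range gains about $\Lambda\log(1/h)$ in log-likelihood, and it competes with about $1/h$ distinguishable false ranges.

We prepare the proof with two lemmas. Scale the data so that $m_0c_0=1$. For a large integer $k_0$ and $k_0\le k\le\infty$, put
$$g_\beta^k(\omega)=a(\beta z)^{-d/2}\cos(\beta z-\vartheta)\{\chi(e^{-k}z)-\chi(e^{-k_0}z)\},\qquad g_\beta=g_\beta^\infty .$$
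By Lemma 1,
$$m_0\hat K_\beta/F^2=1+f_\beta+g_\beta,\qquad|f_\beta|\lesssim\langle z\rangle^{-2}+\langle z\rangle^{-1-d/2}. \tag{10}$$
The functions $f_\beta$ are bounded in $L^{5/3}\cap L^\infty$, and they depend continuously on $\beta$ in the supremum norm. The functions $g_\beta^k$ are bounded in $L^p$ for each $p>2$, and $\|g_\beta^k\|_{L^\infty}\to0$ uniformly as $k_0\to\infty$. Constants below may depend on $\varepsilon$ and $k_0$.

**Lemma 5.** *Uniformly in $\beta,\beta'\in I$:*

1. *$\frac14\|\mathcal A(g_\beta^k)\|_2^2=\Lambda_\Omega(\beta)k+o(k)$ as $k\to\infty$;*
2. *for fixed $\eta>0$, we have $\langle\mathcal A(g_\beta^N-g_\beta^k),\mathcal A(g_{\beta'}^N)\rangle=O(1)$ whenever $k_0\le k\le N<\infty$ and $|\beta-\beta'|\ge\eta e^{-k}$.*

*Proof.* Let $\tilde q(s)=(2\pi)^{-d}\int q(\omega)e^{i\omega\cdot s}d\omega$. The kernel of $\mathcal A(q)$ is $\tilde q(x-y)$, so
$$\langle\mathcal A(q_1),\mathcal A(q_2)\rangle=\int\tilde q_1(s)\tilde q_2(s)\,|\Omega\cap(\Omega+s)|\,ds. \tag{11}$$

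Put $x=\|s\|-\beta$. We claim that
$$|\tilde g_\beta^j(s)-\tilde g_\beta^{j-1}(s)|\lesssim e^{j/2}(1+e^j|x|)^{-2}.$$
For $\|s\|\ge\beta/2$, the Bessel expansion writes the difference as a sum of integrals over $z\asymp e^j$. Their phases are $\pm(\beta\pm\|s\|)z$, and their amplitudes are symbols of order $-1/2$. Two integrations by parts give the claim. For $\|s\|<\beta/2$, use polar coordinates and integrate by parts repeatedly in $z$, noting that $|\beta\pm\mathbf e\cdot s|\ge\beta/2$.

Summing over $j$,
$$|\tilde g_\beta^N(s)-\tilde g_\beta^k(s)|\lesssim|x|^{-1/2}(1+e^k|x|)^{-3/2}. \tag{12}$$
By Plancherel's theorem, $\int(\tilde g_\beta^k)^2=\frac12a^2(2\pi\beta)^{-d}|S^{d-1}|\,k+O(1)$. Since $g_\beta^{k_0}=0$, (12) shows that only $O(1)$ of this mass lies outside any fixed neighborhood of the sphere $\|s\|=\beta$. The kernel is radial and $|\Omega\cap(\Omega+s)|$ is continuous, so (11) gives Point 1.

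For Point 2, use (12) for both factors in (11) and substitute $x=(\beta'-\beta)y$. The result is at most a constant times
$$\int_{\mathbb R}|y|^{-1/2}(1+\eta|y|)^{-3/2}|y-1|^{-1/2}dy<\infty .\qquad ∎$$

**Lemma 6.** *Consider exact data at quasi-uniform sites, and let $\gamma>0$. If $\varepsilon$ is small enough, then for each $\eta>0$ and all large $n$,*
$$\|\mathcal A_n(g_\beta)\|_2^2\lesssim t,\qquad\|\mathcal A_n(g_\beta)\|_1\lesssim\sqrt n,\qquad\tfrac14\|\mathcal A_n(g_{\beta_0})\|_2^2\ge(\Lambda(\beta_0)-\gamma)t,$$
*and $|\langle\mathcal A_n(g_\beta),\mathcal A_n(g_{\beta_0})\rangle|\le\gamma t$ whenever $|\beta-\beta_0|\ge\eta$.*

*Proof.* Put $N=\lceil t\rceil$. The operator $\mathcal A_n(g_\beta-g_\beta^N)$ has rank at most $n$ and norm $O(h^{d/2})$. Its Hilbert–Schmidt norm is therefore $O(1)$, and its trace norm is $O(\sqrt n)$. The first two claims follow by applying (1) to $g_\beta^N$.

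The map $A\mapsto\Pi A\Pi$ is an orthogonal projection for the Hilbert–Schmidt product, and $\Lambda_\Omega\ge\Lambda$. By Lemma 5, the other two claims will follow from
$$\|\mathcal A(g_\beta^N)-\mathcal A_n(g_\beta^N)\|_2^2\le\gamma t/2. \tag{13}$$

Take $\zeta\in C_c^\infty(D)$ with $0\le\zeta\le1$, and let $A_\zeta$ have kernel $\zeta(x)\tilde g_\beta^N(x-y)\zeta(y)$. Then
$$\|\mathcal A(g_\beta^N)-A_\zeta\|_2^2\le2\,|\Omega\setminus\{\zeta=1\}|\int(\tilde g_\beta^N)^2 .$$
The integral is at most $Ct$, with $C$ independent of $\varepsilon$ and $k_0$. Since $|\partial D|=0$, the right side is at most $\gamma t/4$ for suitable $\varepsilon$ and $\zeta$. As $A_\zeta$ is symmetric, it now suffices to show that $\|(\mathrm{Id}-\Pi)A_\zeta\|_2=O(1)$.

Let $f$ be smooth and supported in $\operatorname{supp}\zeta$, and let $v\in L^2(\Omega)$ be a unit vector with $\Pi v=0$. Apply the multiplier $F$ to $v$ and the multiplier $1/F$ to $f$, obtaining $v_1$ and $f_1$. Then $(f,v)=(f_1,v_1)$, $\|v_1\|_{H^\lambda}\lesssim1$, and $v_1$ vanishes at the sites.

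Let $D'\subset D$ be a compact neighborhood of $\operatorname{supp}\zeta$. By (4), $D'$ contributes $O(h^\lambda\|f\|_{H^\lambda})$ to $(f_1,v_1)$. Since $1/F$ is a symbol, its kernel agrees with a Schwartz function outside any neighborhood of the origin. So the complement of $D'$ contributes $O(\|f\|_{H^{-1}})$. Thus
$$\|(\mathrm{Id}-\Pi)f\|_{L^2}\lesssim h^\lambda\|f\|_{H^\lambda}+\|f\|_{H^{-1}} .$$
Apply this to $f=\zeta\,\tilde g_\beta^N(\cdot-y)$ and integrate over $y\in D$. We obtain
$$\|(\mathrm{Id}-\Pi)A_\zeta\|_2^2\lesssim\int(g_\beta^N)^2\{(h\langle z\rangle)^{2\lambda}+\langle z\rangle^{-2}\}\,d\omega=O(1).\qquad ∎$$

*Proof of Theorem 3.* We begin with the likelihood ratios. For large $k_0$, Lemma 2 and (10) show that the spectra of all the operators $\mathcal A(1+f_\beta+g_\beta^k)$ lie in a compact subset of $(0,\infty)$ that does not depend on $k_0$. Take $\Gamma=\mathcal A(1+f_{\beta_0})$ as a reference covariance, and put
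$$A_\beta^k=\Gamma^{-1/2}\mathcal A(f_\beta-f_{\beta_0}+g_\beta^k)\Gamma^{-1/2},\qquad B_\beta^k=\mathrm{Id}-(\mathrm{Id}+A_\beta^k)^{-1}.$$

By (1), the operators $\Gamma^{-1/2}-\mathrm{Id}$, $\mathcal A(f_\beta)$ and $(A_\beta^k)^2$ are bounded in $\|\cdot\|_{5/3}$. Hence both $A_\beta^k$ and $B_\beta^k$ differ from $\mathcal A(g_\beta^k)$ by $O(1)$ in that norm. Since $\|\mathcal A(g_\beta^k)\|_{5/2}=O(1)$, Hölder's inequality gives, for finite $k$ and $k'$,
$$\|B_\beta^k\|_3=O(1),\qquad\langle B_\beta^k,B_{\beta'}^{k'}\rangle=\langle\mathcal A(g_\beta^k),\mathcal A(g_{\beta'}^{k'})\rangle+O(1). \tag{14}$$
The same holds on the range of $\Pi$ with $\mathcal A_n$ in place of $\mathcal A$, and then $k=k'=\infty$ is allowed.

Under the reference law, with expectation $E_*$, the data transformed by $\Gamma^{-1/2}$ form a white noise $\xi$. For a symmetric Hilbert–Schmidt operator $B$, let $X(B)$ be the centered quadratic form $\frac12\{(B\xi,\xi)-\operatorname{tr}B\}$, defined as an $L^2$ limit. Suppose that the spectrum of $\mathrm{Id}-B$ lies in a fixed compact subset of $(0,\infty)$. Diagonalization gives
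$$\Psi(B):=\log E_*e^{X(B)}=\tfrac14\|B\|_2^2+O(\|B\|_3^3). \tag{15}$$
The Gaussian law with covariance $(\mathrm{Id}-B)^{-1}$ has likelihood ratio $\exp\{X(B)-\Psi(B)\}$.

*Point 1.* Use exact data at any quasi-uniform sites. By (10) and Lemma 6,
$$\|K_\beta-K_{\beta_0}\|_n\lesssim\sqrt t,\qquad\|K_\beta-K_{\beta_0}\|_{n,1}\lesssim\sqrt n. \tag{16}$$
Taking $\gamma$ small, the same lemma gives $\|K_\beta-K_{\beta_0}\|_n\to\infty$ for $\beta\ne\beta_0$. For $m\ne m_0$, (16) gives $\|\Sigma_\theta-\Sigma_0\|_n\ge c\sqrt n-O(\sqrt t)$. So $\|\Sigma_\theta-\Sigma_0\|_n\to\infty$ for every $\theta\ne\theta_0$, and the Feldman–Hájek theorem gives orthogonality.

*Point 2.* Choose $\gamma>0$ with $5\gamma<\Lambda(\beta_0)-1$, and take $\varepsilon$ from Lemma 6. Work on the range of $\Pi$ with $k=\infty$. Let $L_\beta$ be the resulting likelihood ratio, so that $\log L_\beta-\mathcal L_n(m_0,\beta)$ does not depend on $\beta$.

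We first eliminate $m$. Put $y_\beta=Y'\Sigma_{(m_0,\beta)}^{-1}Y/n$. By (7) and (16), $\sup_\beta|y_\beta-1|=O_P(n^{-1/2})$. Hence, uniformly in $\beta$,
$$\sup_{m>0}\mathcal L_n(m,\beta)-\mathcal L_n(m_0,\beta)=\tfrac n2(y_\beta-1-\log y_\beta)=O_P(1). \tag{17}$$

Under the true law, $\log L_{\beta_0}$ has mean $\frac14\|\mathcal A_n(g_{\beta_0})\|_2^2+O(1)$ and variance $O(t)$. By Lemma 6, $\log L_{\beta_0}\ge(1+3\gamma)t$ with probability tending to one.

Fix $\eta>0$ and let $|\beta-\beta_0|\ge\eta$. For large $k_0$, the operator norm of $B_{\beta_0}$ is small enough for (15) to apply to $B_\beta+B_{\beta_0}$. Under the true law, (14), (15) and Lemma 6 give
$$E\,L_\beta=E_*(L_\beta L_{\beta_0})=\exp\{\tfrac12\langle B_\beta,B_{\beta_0}\rangle+O(1)\}\lesssim e^{\gamma t/2}.$$
Take a grid of mesh $h^{1+\gamma}$ in $\{\beta\in I:|\beta-\beta_0|\ge\eta\}$. By Markov's inequality, with probability tending to one, $\log L_\beta\le(1+2\gamma)t$ at all grid points.

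Here $r_n=1/h$. By Lemma 3 and (16), the quadratic form $\partial_\beta\log L_\beta$ has mean $O(\sqrt t/h)$, and its centered part has $L^p$ norm $O(1/h)$ for each finite $p$. By Hölder's inequality in $\beta$, the largest oscillation of $\log L_\beta$ between neighboring grid points is
$$O_P\big(h^{(1+\gamma)(1-1/p)}\sqrt t/h\big),$$
which is $o_P(1)$ for large $p$. Together with (17), this shows that $|\hat\beta_n-\beta_0|<\eta$ with probability tending to one. Finally, $\hat m_n/m_0=y_{\hat\beta_n}$ with probability tending to one, so $\hat\sigma_n^2$ is consistent too.

*Point 3.* We adapt the truncated second moment argument for multiplicative chaos of Berestycki (2017). The view of chaos as an averaged likelihood ratio appears in Shamov (2016). By conditioning on the errors, it is enough to prove the bound (20) below for exact data.

Let $\Lambda(\beta_0)<1$. Choose $\varepsilon$, $\gamma>0$ and an interval $J$ around $\beta_0$ such that $\Lambda_\Omega\le1-3\gamma$ on $J$. Take $k_0$ large and then shorten $J$, so that $|J|<e^{-k_0}$ and $\|B_\beta^k\|_\infty\le1/6$ on $J$. We work on all of $L^2(\Omega)$. By (14) and Lemma 5,
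$$\tfrac14\|B_\beta^k\|_2^2\le(1-2\gamma)k+O(1). \tag{18}$$

For finite $N$, let $P_\beta^N$ be the law of the Gaussian process indexed by $L^2(\Omega)$ with covariance $\mathcal A(1+f_\beta+g_\beta^N)$. Let $L_\beta$ now denote its likelihood ratio. All bounds below are uniform in $N$. For $Q>0$, define the event
$$\mathcal G_\beta=\big\{X(B_\beta^k)\le\tfrac12\langle B_\beta^k,B_\beta^N\rangle+\gamma k+Q\ \text{ for all }k_0\le k\le N\big\}.$$

By (15) and (18), the expectation of $\exp\{\frac\gamma2X(B_\beta^k)\}$ under $P_\beta^N$ is at most
$$\exp\big\{\tfrac\gamma4\langle B_\beta^k,B_\beta^N\rangle+\tfrac{\gamma^2}4k+O(1)\big\}.$$
So the $k$th inequality in $\mathcal G_\beta$ fails with probability $O(e^{-\gamma^2k/4-\gamma Q/2})$. Summing over $k$ gives $P_\beta^N(\mathcal G_\beta^c)\lesssim e^{-\gamma Q/2}$.

For distinct $\beta,\beta'\in J$, put $k=\min(N,\lceil-\log|\beta-\beta'|\rceil)$. Abbreviate $B=B_\beta^N$, $B'=B_{\beta'}^N$ and $B^k=B_\beta^k$. The indicator of $\mathcal G_\beta$ is at most $\exp\{\frac12\langle B^k,B\rangle+\gamma k+Q-X(B^k)\}$. Therefore, by (15),
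$$\begin{aligned}\log E_*(L_\beta L_{\beta'}1_{\mathcal G_\beta})&\le\tfrac12\langle B^k,B\rangle+\gamma k+Q+\Psi(B+B'-B^k)-\Psi(B)-\Psi(B')\\&=\tfrac14\|B^k\|_2^2+\tfrac12\langle B-B^k,B'\rangle+\gamma k+Q+O(1).\end{aligned}$$
The last inner product vanishes if $k=N$. Otherwise it is $O(1)$, by (14) and Lemma 5. With (18), this gives
$$E_*(L_\beta L_{\beta'}1_{\mathcal G_\beta})\lesssim e^Q|\beta-\beta'|^{\gamma-1}. \tag{19}$$

Let $\tilde\beta$ be any statistic. Two values within $\eta$ of $\tilde\beta$ are within $2\eta$ of each other. The Cauchy–Schwarz inequality and (19) therefore give
$$\begin{aligned}\int_JP_\beta^N(|\tilde\beta-\beta|\le\eta)\,d\beta&\le\int_JP_\beta^N(\mathcal G_\beta^c)\,d\beta+\Big(\iint_{|\beta-\beta'|\le2\eta}E_*(L_\beta L_{\beta'}1_{\mathcal G_\beta})\,d\beta\,d\beta'\Big)^{1/2}\\&\lesssim e^{-\gamma Q/2}+e^{Q/2}\eta^{\gamma/2}.\end{aligned} \tag{20}$$

Apply this to a function of the values of the process at $T_{s_1},\dots,T_{s_n}$. By (1) and (10), their covariance matrix converges to the nonsingular matrix $m_0[K_\beta]$ as $N\to\infty$. Their law thus converges in total variation. So (20) holds with $P(m_0,\beta)$ in place of $P_\beta^N$, uniformly over designs and estimators.

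By Fatou's lemma, the right side of (20) bounds the measure of the set of $\beta\in J$ at which $\tilde\beta_n$ is consistent. Let $\eta\to0$ and then $Q\to\infty$. Countably many such intervals $J$ cover $\{\Lambda<1\}$, which completes the proof. ∎

## 6. Illustrations

The spherical model is $\varphi(r)=(1-r)_+^2(1+r/2)$. The cubic model is $(1-r)_+^4(1+4r+3r^2+\frac34r^3)$. The circular model is $\frac4\pi\int_r^1(1-x^2)^{1/2}dx$ for $r\le1$. All three satisfy Condition A in the dimensions where they are valid.

**Table 1.** Optimal rate for $\beta$ at quasi-uniform sites. Rates with an unknown nugget are in parentheses.

| Model | $\nu$ | $\alpha$ | $d=1$ | $d=2$ | $d=3$ |
|---|---|---|---|---|---|
| Circular, $\varphi_{3/2,0}$ | 1/2 | 3/2 | critical | $n$ ($n^{2/3}$) | not valid |
| Spherical, $\varphi_{2,0}$ | 1/2 | 2 | not estimable | $n^{3/4}$ ($n^{1/2}$) | $n^{5/6}$ ($n^{5/8}$) |
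| Cubic, $\varphi_{3,1}$ | 3/2 | 4 | not estimable | $n^{3/4}$ ($n^{3/10}$) | $n^{5/6}$ ($n^{5/12}$) |
| $\varphi_{4,2}$ | 5/2 | 6 | not estimable | $n^{3/4}$ ($n^{3/14}$) | $n^{5/6}$ ($n^{5/16}$) |

For the critical entry, take $D=(0,T)$ with $T>\beta$. Then $\Lambda(\beta)=a^2(T-\beta)/(8\pi\beta)$. Here $c_0=|\varphi'(0+)|/\pi$, so the proof of Lemma 1 gives $a=\Gamma(5/2)b(1)/|\varphi'(0+)|$. Thus $a^2=\pi/2$ for the circular model, and $a^2=\pi/4$ for the Askey function $\varphi_{3/2,0}(r)=(1-r)_+^{3/2}$. Respectively,
$$\Lambda(\beta)=\frac{T-\beta}{16\beta}\qquad\text{and}\qquad\Lambda(\beta)=\frac{T-\beta}{32\beta}.$$

For the circular model, any two distinct ranges below $T$ give orthogonal measures. ML is consistent for $\beta<T/17$, yet every estimator is inconsistent at almost every $\beta>T/17$. For the Askey function the threshold is $T/33$.

## 7. Concluding remarks

The index $\delta$ decides whether a compact support can be learned on a fixed domain. For $\delta>d/2$ it cannot. For $\delta<d/2$, ML estimates it efficiently as soon as the domain contains two points at that distance. For $\delta=d/2$, the answer depends on $\Lambda$. In particular, the condition $\mu>\lambda+d/2$ of Bevilacqua et al. (2019) is sharp.

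Those authors also show that, for $\mu>\lambda$, kriging with any fixed support is asymptotically efficient. So for $\lambda<\mu<\lambda+d/2$ the data determine very precisely a parameter that has no first order effect on interpolation. This precision comes from pairs of sites at distance close to $\beta$, and it relies on the assumed shape of the edge. It also concerns the global maximizer of the likelihood, which a local optimizer may miss.

Several cases are not settled here: the boundary $\Lambda=1$, edge exponents $\alpha\le1$ such as that of the triangular model, consistency of ML at $\delta=d/2$ with a nugget, and the limit law for designs that are not quasi-uniform.
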